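\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbf R}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fN}{\mathfrak N}
\newcommand{\rY}{\mathrm Y}
\newcommand{\rU}{\mathrm U}
\newcommand{\Y}{\mathscr Y}
\newcommand{\YD}{\mathscr Y^{\mathrm{Dr}}}
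\newcommand{\cH}{\mathcal H}
\newcommand{\sv}{\mathsf v}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Drinfeld type presentations for all symmetric pairs]{Drinfeld type presentations of twisted Yangians for all symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B37.}
\keywords{Drinfeld presentation, twisted Yangians, Satake diagrams}

\begin{abstract}
We establish a Drinfeld type current presentation for the twisted Yangian attached to an arbitrary nontrivial involution of a complex simple Lie algebra. Such presentations were known for quasi-split pairs and for type AII. The relations take a single closed form in all types, with a Casimir operator in place of the Cartan matrix.
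\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem}
A Yangian can be described by the generators $x,J(x)$ of \cite{Dr85}, by an R-matrix, or by the currents of \cite{Dr88}. Highest weight theory, $q$-characters and shifted Yangians rest on the third description. Each involution $\theta$ of a simple Lie algebra $\g$ determines a coideal subalgebra of the Yangian, called a twisted Yangian, which deforms the enveloping algebra of
\[
\g[z]^\theta=\{\phi\in\g[z]\mid \theta\phi(z)=\phi(-z)\}.
\]
It has been defined through R-matrices for the classical symmetric pairs \cite{Ol92,MR02,GR16} and through $J$-generators for all pairs \cite{Ma02,BR17}.

Lu, Wang and Zhang \cite{LWZa} found a current presentation in type AI, and proposed to look for one for general twisted Yangians. They treated all split types in \cite{LWZb}, and Lu and Zhang \cite{LZ24} treated the quasi-split types. These algebras were identified with coideal subalgebras by Lu and by Huang and Lu \cite{Lu25,HL26}. Regelskis \cite{Re26a,Re26b} matched them with the R-matrix presentations in types B, C and D. For Satake diagrams with black nodes, the only results of this kind known to us are the parabolic presentations in type AII of Lu, Peng, Tappeiner, Topley and Wang \cite{LPT25}, which are analogues of those of Brundan and Kleshchev \cite{BK05}.

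This leaves most pairs in the families AIII and BDI, the families CII and DIII, and the exceptional pairs EIII, EIV, EVI, EVII, EIX and FII. Their new feature is that the centralizer $\fl$ of a Cartan subspace is not abelian, so that the analogues of the Cartan currents do not commute.

\subsection{Our approach}
We give a current presentation for every involution $\theta\neq\mathrm{id}$; see Theorem~\ref{thm:main}. A white node $i$ of the Satake diagram determines an irreducible $\fl$-module $W_i\subset\g$. Let $W=\bigoplus_iW_i$. There is a root current $b$ with components indexed by $W$, and a current $H(u)$ with components indexed by $W\otimes W$. The Casimir tensor of $\fl$ acts on $W\otimes W$ and determines explicit polynomials $\Theta,\wt\Theta$ of degree at most two. With $R=\wt\Theta\Theta^{-1}$, the two basic relations read
\begin{align*}
b_1b_2\,\Theta(z_1-z_2)\phi-b_2b_1\,\wt\Theta(z_1-z_2)\phi&=\Res_u H(u)\,\Theta(2u)\,\phi(u,-u),\\
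H_{12}(u)\,b_3&=b_3\,H_{12}(u)\,R_{13}(u-z)R_{23}(-u-z),
\end{align*}
in the notation of \S\ref{ss:notation}. The other relations are a reflection equation and a symmetry condition for $H(u)$, and the relations of the fixed point Lie algebra $\fk$ in degree zero. The last of these play the role of the finite type Serre relations in \cite{LWZb}. Each current relation involves a Satake subdiagram of real rank at most two, as anticipated in \cite[\S1.3]{LWZa}. In type AI we recover the presentation of the special twisted Yangian in \cite{LWZa}, with Serre relations in degree zero only.

We work inside the Yangian, and the proof has three steps. First, we construct commuting elements $T(h)$ of degree one, and define the root currents by repeated commutators with them. In the quasi-split types such elements appear in \cite{Lu25,HL26}. Their use as shift operators goes back to Levendorskii \cite{Le93a}.

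Second, we evaluate the coaction in a fundamental module and conjugate it by a triangular matrix $F$ which diagonalizes the $T(h)$. The recursion for $F$ is modelled on the construction of the lower triangular part of the universal R-matrix by Gautam, Toledano Laredo and Wendlandt \cite{GTW21}. In real rank one, $F$ is a Gauss factor of Sklyanin's boundary monodromy matrix \cite{Sk88}. This forces certain blocks of the conjugated coaction to vanish, and the vanishing passes to arbitrary rank. All the current relations are then read off from the top $2\times2$ corner.

Third, we show that the relations are complete. As in \cite{LWZb}, we reduce this to a statement about the current algebra of a nilpotent Lie algebra. Here the only possible obstruction is an invariant bilinear form, and we prove that it vanishes.

\subsection{Future directions}
The identity involution is not covered: it has no white nodes, and hence no root currents in our sense. We also do not compute closed forms for Serre relations of positive degree, which Theorem~\ref{thm:main} shows to be redundant. It would be natural to use the presentation to define shifted twisted Yangians for all Satake diagrams, extending \cite{LPT25}, and to look for its analogue for affine $\imath$quantum groups.

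\subsection{Organization}
Section~\ref{sec:tY} recalls twisted Yangians and introduces the shift operators. Section~\ref{sec:GD} studies the Gauss decomposition. The current relations are derived in Section~\ref{sec:rel}. The presentation is stated, illustrated and proved in Section~\ref{sec:Dr}.

\section{Twisted Yangians}\label{sec:tY}

In this section we fix notation and construct the root currents. We work over $\bC$, write $\{x,y\}=xy+yx$, and denote the flip of two tensor factors by $P$.

\subsection{Symmetric pairs}
We refer to \cite{Ar62} for the following facts. Let $\g$ be a semisimple Lie algebra with an involution $\theta$, and let $\fk$ and $\fp$ be the eigenspaces for $1$ and $-1$. Fix a $\theta$-invariant form $(\cdot,\cdot)$ which is a positive multiple of the Killing form on each simple ideal. Let $\fa\subset\fp$ be a Cartan subspace, and let $\fl=\fm\oplus\fa$, with $\fm\subset\fk$, be its centralizer. Choose a Cartan subalgebra $\fh\supset\fa$ and simple roots $\alpha_i$ $(i\in I)$ such that
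\[
\g=\theta\fn\oplus\fl\oplus\fn,
\]
where $\fl\oplus\fn$ is a standard parabolic subalgebra. The Satake diagram consists of the partition $I=I_\bullet\sqcup I_\circ$, where $I_\bullet$ indexes the simple roots of $\fl$, and of an involution $\tau$ of $I_\circ$. The subspace $\fa\subset\fh$ is cut out by $\alpha_k=0$ $(k\in I_\bullet)$ and $\alpha_i=\alpha_{\tau i}$ $(i\in I_\circ)$.

Let $\rho\in\fa$ satisfy $\alpha_i(\rho)=1$ for all $i\in I_\circ$, and let $\g=\bigoplus_n\g_n$ be the grading by $\ad\rho$. Then $\g_0=\fl$, and $\fn$ is generated by
\[
W:=\g_1=\bigoplus_{i\in I_\circ}W_i,
\]
where $W_i$ is the irreducible $\fm$-module generated by the root space of $\alpha_i$. Put
\[
\la x\otimes y\ra=(x,\theta y)\qquad(x,y\in W).
\]
This symmetric $\fm$-invariant form puts $W_i$ in duality with $W_{\tau i}$, and vanishes on $W_i\otimes W_j$ for $j\ne\tau i$. With dual bases $\{l_a\},\{l^a\}$ of $\fl$, define $\Omega\in\End(W\otimes W)$ by
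\[
\Omega(x\otimes y)=\sum_a[l_a,x]\otimes[l^a,y].
\]
Set $d_i=\frac12(\alpha_i,\alpha_i)$. For $i\in I_\circ$, let $\g^{(i)}$ be the semisimple subalgebra attached to $I_\bullet\cup\{i,\tau i\}$. It is $\theta$-stable and has real rank one.

For each positive root $\alpha$, choose root vectors $e_\alpha,f_\alpha$ of weights $\alpha,-\alpha$ with $(e_\alpha,f_\alpha)=1$. The symbol $\sum_\alpha$ denotes a sum over the roots of $\fn$, and $n_\alpha=\alpha(\rho)$. The vectors $\theta f_\alpha$ and $\theta e_\alpha$ also form dual bases of $\fn$ and $\theta\fn$, so
\begin{equation}\label{eq:dual}
\sum_\alpha\alpha(h)\,e_\alpha\otimes f_\alpha=\sum_\alpha\alpha(h)\,\theta f_\alpha\otimes\theta e_\alpha\qquad(h\in\fa).
\end{equation}
For $x\in\g$ we write $b(x)=x+\theta x\in\fk$.

\subsection{Yangians}
The Yangian $\rY=\rY(\g)$ of \cite{Dr85} is generated by $\g$ and elements $J(x)$, linear in $x\in\g$, with $[x,J(y)]=J([x,y])$. It is a Hopf algebra in which $\g$ is primitive and
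\[
\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac12[x\otimes1,\Omega_\g],
\]
where $\Omega_\g$ is the Casimir tensor. The defining relations are invariant under $\theta$ and under $J\mapsto-J$. Hence there is an algebra involution
\[
\psi(x)=\theta x,\qquad\psi(J(x))=-J(\theta x).
\]
The shift $\pi_u$ of a representation $\pi$ is given by $\pi_u(x)=\pi(x)$ and $\pi_u(J(x))=\pi(J(x))+u\pi(x)$. We use the following standard facts.

\begin{enumerate}
\item[(Y1)] \cite{Le93b} For the filtration with $\deg x=0$ and $\deg J(x)=1$, we have $\gr\rY=\rU(\g[z])$, and $J(x)$ has symbol $xz$.

\item[(Y2)] \cite{Dr88,GRW19} The elements
\[
t(h)=J(h)-\tfrac14\sum_{\beta>0}\beta(h)\{e_\beta,f_\beta\}\qquad(h\in\fh)
\]
commute. If $\g'$ is the semisimple subalgebra attached to $I'\subset I$, there is an embedding $\rY(\g')\to\rY$ which fixes $\g'$ and sends $t(h)$ to $t(h)$ for $h\in\fh\cap\g'$. Its image commutes with $t(h)$ whenever $h$ centralizes $\g'$.

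\item[(Y3)] \cite{Dr85,GTW21} For a finite-dimensional representation $(V,\pi)$, the homomorphisms $(1\otimes\pi_u)\Delta$ and $(1\otimes\pi_u)\Delta^{\mathrm{op}}$ are conjugate by an element of $1+u^{-1}(\rY\otimes\End V)[[u^{-1}]]$.

\item[(Y4)] \cite{Dr85}, \cite[\S12.1]{CP94} For each $i\in I$ there is a finite-dimensional irreducible $\rY$-module $V$ of highest weight $\varpi_i$, unique up to shift, called a fundamental module. Its highest weight space is a line, and all other weights are $\leq\varpi_i-\alpha_i$. If $i\in I'$, the weight spaces with weights in $\varpi_i-\sum_{k\in I'}\bN\alpha_k$ form a fundamental module of $\rY(\g')$. Suppose that the coefficient of $\alpha_i$ in the highest root $\vartheta$ of its simple ideal is $(\vartheta,\vartheta)/(\alpha_i,\alpha_i)$. Then $V$ is irreducible over $\g$, and $J(x)$ acts as $cx$ for a constant $c$.
\end{enumerate}

\subsection{Twisted Yangians}
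Let $C\in\rU(\fk)$ be the Casimir element for the restriction of $(\cdot,\cdot)$.

\begin{dfn}[\cite{Ma02,BR17}]
The \emph{twisted Yangian} $\Y$ is the subalgebra of $\rY$ generated by $\fk$ and the elements
\[
B(y)=J(y)-\tfrac14[y,C]\qquad(y\in\fp).
\]
\end{dfn}

It is a right coideal: $\Delta(\Y)\subset\Y\otimes\rY$. Suppose that $\g$ is simple and $\theta\ne\mathrm{id}$. Lu \cite[Theorem~A]{Lu26} proved that every right coideal subalgebra of $\rY$ with associated graded algebra $\rU(\g[z]^\theta)$ is isomorphic to $\Y$. The same holds for left coideals, by applying $J\mapsto-J$. Our presentation therefore applies to all such realizations, including the R-matrix ones. Lu's theorem is not used in the proofs below.

\subsection{Shift operators}
For $h\in\fa$ define
\begin{equation}\label{eq:T}
T(h)=t(h)-\tfrac12\sum_\alpha\alpha(h)\,e_\alpha\,\theta(f_\alpha).
\end{equation}

\begin{lem}\label{lem:T}
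Let $h,h'\in\fa$.
\begin{enumerate}
\item We have $T(h)\in\Y$ and
$\Delta T(h)=T(h)\otimes1+1\otimes T(h)-\sum_\alpha\alpha(h)\,b(f_\alpha)\otimes e_\alpha$.
\item The element $T(h)$ commutes with $\fm$. If $\alpha_i(h)=0$, it commutes with $\fk\cap\g^{(i)}$.
\item We have $[T(h),T(h')]=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put
\[
X_+(h)=\sum_\alpha\alpha(h)e_\alpha\theta(f_\alpha),\qquad X_-(h)=\theta X_+(h),\qquad Q(h)=\tfrac14\sum_\alpha\alpha(h)b(e_\alpha)b(f_\alpha).
\]
The difference $C-\frac12\sum_\alpha b(e_\alpha)b(f_\alpha)$ is the Casimir element of $\fm$. Together with \eqref{eq:dual}, this gives
\begin{equation}\label{eq:hC}
[h,C]=X_+(h)-X_-(h),\qquad 4Q(h)=\sum_\alpha\alpha(h)\{e_\alpha,f_\alpha\}+X_+(h)+X_-(h).
\end{equation}
Hence $T(h)=B(h)-Q(h)\in\Y$. The non-primitive part of $\Delta t(h)$ is $-\sum_\alpha\alpha(h)f_\alpha\otimes e_\alpha$. By \eqref{eq:dual}, that of $\Delta X_+(h)$ is $2\sum_\alpha\alpha(h)\theta f_\alpha\otimes e_\alpha$. This proves (1).

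The maps $B$ and $b$ are $\fk$-equivariant. The tensor \eqref{eq:dual} is $\fl$-invariant, and it is $\g^{(i)}$-invariant if $\alpha_i(h)=0$. This proves (2).

The $\psi$-even and $\psi$-odd parts of $T(h)$ are $J(h)-Q(h)$ and $-\frac14[h,C]$. By \eqref{eq:hC}, both $[J(h),[h',C]]$ and $[Q(h),h']$ depend on $h,h'$ only through the products $\alpha(h)\alpha(h')$. They are therefore symmetric in $h,h'$, and so is $[Q(h),[h',C]]=[[Q(h),h'],C]$. Thus $[T(h),T(h')]$ is fixed by $\psi$. By (Y2) and \eqref{eq:T}, this commutator is a sum of eigenvectors of $\ad\rho$ with positive eigenvalues. Since $\psi(\rho)=-\rho$, it vanishes.
\end{proof}

\begin{lem}\label{lem:lead}
Let $h\in\fa$ satisfy $\alpha_i(h)\in\bN$ for all $i$, and let $\rY=\bigoplus_n\rY_n$ be the grading by $\ad h$. The projection onto $\rY_0$ is an injective algebra homomorphism on the centralizer of $T(h)$.
\end{lem}

\begin{proof}
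Symmetrization embeds $\rU(\g[z])$ into $\bigoplus_k\g^{\otimes k}[z_1,\dots,z_k]$ as a module over $\g[z]$. On a product of eigenspaces of $\ad h$ with eigenvalues $n_1,\dots,n_k$, the element $hz$ acts as multiplication by $\sum_an_az_a$. Hence the centralizer of $hz$ in $\rU(\g[z])$ is $\rU(\g^h[z])$, where $\g^h$ is the centralizer of $h$.

Let $a\neq0$ commute with $T(h)$, and let $a_n\in\rY_n$ be its lowest nonzero component. By \eqref{eq:T}, $a_n$ commutes with $t(h)$, so its symbol commutes with $hz$. Therefore $n=0$, which proves the lemma.
\end{proof}

Set $T=T(\rho)$. The \emph{root currents} have the modes
\begin{equation}\label{eq:bdef}
b^{(r)}(x)=(\ad T)^r\,b(x)\in\Y\qquad(x\in W,\ r\in\bN).
\end{equation}
We assemble them into the linear map $b\colon W[z]\to\Y$ with $b(xz^r)=b^{(r)}(x)$. The element $b^{(r)}(x)$ has filtration degree $r$ and symbol $xz^r+\theta(x)(-z)^r$.

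\section{Gauss decomposition}\label{sec:GD}

In this section we conjugate the coaction in a fundamental module and determine the shape of the result. Fix $i\in I_\circ$ and put $d=d_i$. Let $\rho'$ be the element $\rho$ of $\g^{(i)}$. Then $\rho-\rho'\in\fa$ centralizes $\g^{(i)}$.

\subsection{The top of a fundamental module}\label{ss:top}
Let $(V,\pi)$ be a fundamental module at $i$, and let $V'\subset V$ be the fundamental $\rY(\g^{(i)})$-module of (Y4). The ideals of $\g^{(i)}$ contained in $\fk$ act trivially on $V'$. After discarding them, the possibilities are as follows, up to dualizing $V'$ \cite{Ar62}. The last column is used in \S\ref{ss:rk1}.
\begin{equation}\label{eq:table}
\begin{array}{l|c|c}
\text{pair of real rank one}&V'&V^-\\ \hline
(\mathfrak{sl}_{n+1},\mathfrak{gl}_n),\ n\ge1&\bC^{n+1}&\bC\\
(\mathfrak{so}_{n+1},\mathfrak{so}_n),\ n\ge4&\bC^{n+1}&\bC\\
(\mathfrak{sp}_{2n+2},\mathfrak{sp}_2\oplus\mathfrak{sp}_{2n}),\ n\ge2&\Lambda^2\bC^{2n+2}/\bC&\bC^2\otimes\bC^{2n}\\
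(\mathfrak f_4,\mathfrak{so}_9)&\bC^{26}&\bC^{16}\\
(\mathfrak{sl}_2\oplus\mathfrak{sl}_2,\mathfrak{sl}_2)&\bC^2&
\end{array}
\end{equation}
In every row, the last assertion of (Y4) applies to $V'$.

Let $V_n$ be the eigenspace of $\rho$ in $V$ with eigenvalue $\varpi_i(\rho)-n$. Then $V_0$ is spanned by a highest weight vector $\sv$. Let $\sv^*\in V_0^*\subset V^*$ satisfy $\sv^*\sv=1$. We have $V_1\subset V'$, and $V'$ is irreducible over $\g^{(i)}$. Hence $V_1=\g_{-1}\sv$, and $x\mapsto\sv^*x$ identifies $W_i$ with $V_1^*$.

Put $t_u=\pi_u(t(\rho))$. It commutes with $\fl$, so it acts by scalars on $V_0$ and $V_1$. We fix the shift of $V$ by requiring
\begin{equation}\label{eq:norm}
\sv^*[t_u,x]=u\,\sv^*x\qquad(x\in W_i).
\end{equation}
For $\xi=x\otimes y\in W_i\otimes W_j$, write $\sv^*(\xi)=\sv^*xy\in V_2^*$. Define commuting operators on $W_i\otimes W_j$ by
\[
G=d\delta_{ij}(1+P)-\Omega,\qquad M=\tfrac12\Omega-\tfrac d2\delta_{ij}(1-P).
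\]

\begin{lem}\label{lem:top}
Let $\xi=x\otimes y\in W_i\otimes W_j$ and $f\in\g_{-1}$.
\begin{enumerate}
\item If $G\xi=\sum x'\otimes y'$, then $\sv^*(\xi)f=\sum(y',f)\,\sv^*x'$.
\item We have $\sv^*[t_u,xy]=\sv^*\big((2u-M)\xi\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $\fl$ acts on $\sv^*$ by the character $\varpi_i$, and $\sv^*f_\alpha=0$. Moreover,
\[
[y,f]=\sum_a([l^a,y],f)\,l_a,\qquad\sum_a\varpi_i(l^a)[l_a,y]=d\delta_{ij}y,\qquad\varpi_i([y,f])=d\delta_{ij}(y,f).
\]
Now (1) follows from $\sv^*xyf=\sv^*[y,f]x+\sv^*[x,[y,f]]+\sv^*[x,f]y$.

For (2), let $\Omega_n\in\g_n\otimes\g_{-n}$ be the components of $\Omega_\g$, and let $\mu$ denote multiplication. Then $t(\rho)=J(\rho)-\frac14\mu(\sum_n|n|\Omega_n)$. Invariance of $\Omega_\g$ gives $[y\otimes1,\Omega_n]=-[1\otimes y,\Omega_{n+1}]$. Hence $Z=\sum_{n\ge0}[y\otimes1,\Omega_n]$ satisfies
\[
Z-PZ=[y\otimes1,\Omega_\g],\qquad Z+PZ=-\Big[y\otimes1+1\otimes y,\sum_n|n|\Omega_n\Big].
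\]
It follows that
\begin{equation}\label{eq:ty}
[t(\rho),y]=J'(y)+\tfrac12\sum_al^a[l_a,y]-\tfrac12\sum_\alpha f_\alpha[y,e_\alpha],
\end{equation}
where $J'(y)=J(y)-\frac14\mu[y\otimes1,\Omega_\g]$. On each simple ideal, $J'-J$ is a multiple of the identity. By \eqref{eq:norm} and \eqref{eq:ty}, we have $\sv^*J'(x)=(u-\frac d2)\sv^*x$ in the representation $\pi_u$. We next show that
\begin{equation}\label{eq:xJ}
\sv^*xJ'(y)=(u-\tfrac d2)\,\sv^*xy.
\end{equation}
If $j\neq i$, then $\sv^*y=\sv^*J'(y)=0$ for weight reasons, and \eqref{eq:xJ} follows from $[x,J'(y)]=[J'(x),y]$. If $j=i$, then by (Y2) assertion (2) concerns only the action of $\rY(\g^{(i)})$ on $V'$. In this case we may assume $\g=\g^{(i)}$, and then \eqref{eq:xJ} follows from (Y4).

Finally, \eqref{eq:ty} and \eqref{eq:xJ} give
\[
\sv^*x[t_u,y]=\big(u-\tfrac d2+\tfrac d2\delta_{ij}\big)\sv^*xy-\tfrac12\sv^*(\Omega\xi)+\tfrac d2\sv^*[x,y]=\sv^*\big((u-M)\xi\big).
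\]
Adding $\sv^*[t_u,x]y=u\,\sv^*(\xi)$ proves (2).
\end{proof}

\subsection{The lower triangular factor}
We work in $(\rY\otimes\End V)((u^{-1}))$. The \emph{degree} of an element refers to the action of $\ad\rho$ on $\End V$. We write $X_{mn}$ for the block of $X$ from $V_n$ to $V_m$; it has degree $n-m$. When tensor signs are omitted, $T(h)$ and $b(\cdot)$ lie in the first factor, and root vectors act on $V$.

Consider the two homomorphisms on $\Y$ given by
\[
\Delta_+=(1\otimes\pi_u)\Delta,\qquad\Delta_-=(1\otimes\pi_u\psi)\Delta.
\]
For $y\in W$, both send $b(y)$ to $b(y)+y+\theta y$. Put $A=T+t_u$. By Lemma~\ref{lem:T}(1) and \eqref{eq:dual}, the difference $\Delta_+(T)-A$ is a sum of terms of positive degree, while
\[
\Delta_-(T)=A-N,\qquad N=\sum_\alpha n_\alpha\Big(b(e_\alpha)\otimes f_\alpha+\tfrac12\otimes\theta(e_\alpha)f_\alpha\Big).
\]
On elements of degree $n$ we have $\ad A=nu+\ad(T+t_0)$, which is invertible for $n\ne0$. Hence there is a unique $F$ such that $F-1$ is a sum of terms of negative degree and
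\begin{equation}\label{eq:F}
[A,F]=NF.
\end{equation}
Its coefficients lie in $\Y\otimes\End V$. Define a homomorphism
\[
\Psi\colon\Y\longrightarrow(\Y\otimes\End V)((u^{-1})),\qquad\Psi(a)=F^{-1}\Delta_-(a)F.
\]
Equation \eqref{eq:F} says that $\Psi(T)=A$.

\begin{lem}\label{lem:wt}
Suppose that $a\in\Y$ commutes with $T(h)$, where $h\in\fa$. Then $\Psi(a)$ commutes with $1\otimes\pi(h)$. In particular, $\Psi(a)$ is block diagonal if $[T,a]=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:T}(3), $\Psi(T(h))$ commutes with $A$, so it has degree zero. It therefore equals $T(h)+\pi_u(t(h))$. A component of $\Psi(a)$ on which $\ad(1\otimes\pi(h))$ has eigenvalue $\nu$ is thus killed by $\nu u+\ad(T(h)+\pi(t(h)))$. This operator is invertible unless $\nu=0$.
\end{proof}

\subsection{The real rank 1 case}\label{ss:rk1}
The matrix $K$ in the next proof is found by the spectral decomposition method of \cite{Ma02}.

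\begin{prop}\label{prop:S}
Assume that $\g=\g^{(i)}$. There is $S\in1+u^{-1}(\rY\otimes\End V)[[u^{-1}]]$ with $S\Delta_+(a)=\Delta_-(a)S$ for all $a\in\Y$. Its block Gauss decomposition has the form $S=FDE$, where $F$ is given by \eqref{eq:F}, $E$ is upper unitriangular, and $D$ is block diagonal with $[A,D]=0$.
\end{prop}

\begin{proof}
By (Y4), $\pi_u(J(x))=wx$ with $w=u+c$. For $y\in\fp$ we get
\[
\pi_u(B(y))=wy-\tfrac14[y,C],\qquad\pi_u\psi(B(y))=wy+\tfrac14[y,C].
\]
In the first four rows of \eqref{eq:table}, there is a decomposition $V=V^+\oplus V^-$ into $\fk$-modules with $\fp V^\pm\subset V^\mp$, and $V^-$ is irreducible. Let $c_0$ be the eigenvalue of $C$ on $V^-$, and put
\[
K=\frac{4w+c_0-C}{4w-c_0+C}\in1+u^{-1}(\End V)[[u^{-1}]].
\]
We have $[y,C]=(c_0-C)y$ on $V^-$ and $[y,C]=y(C-c_0)$ on $V^+$, while $K=1$ on $V^-$. Hence $K\pi_u(a)=\pi_u\psi(a)K$ for $a=B(y)$, and so for all $a\in\Y$. In the last row of \eqref{eq:table}, $C$ acts by a scalar and the same holds with $K=1$.

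Since $\Delta^{\mathrm{op}}(\Y)\subset\rY\otimes\Y$, the element $1\otimes K$ conjugates $(1\otimes\pi_u)\Delta^{\mathrm{op}}$ into $(1\otimes\pi_u\psi)\Delta^{\mathrm{op}}$ on $\Y$. Applying (Y3) to $\pi_u$ and to $\pi_u\psi=(\pi\psi)_{-u}$ now yields $S$.

As $S$ has constant term $1$, it has a block Gauss decomposition $S=F'DE$. We obtain
\[
F'^{-1}\Delta_-(T)F'=DE\,\Delta_+(T)\,E^{-1}D^{-1}.
\]
The left side is $A$ plus terms of negative degree. The right side is $DAD^{-1}$ plus terms of positive degree. Hence both sides equal $A$, so $F'=F$ and $[A,D]=0$.
\end{proof}

\subsection{Arbitrary rank}

\begin{prop}\label{prop:key}
Let $y\in W_j$. Then $\Psi(b(y))_{n0}=0$ for $n\ge2$. The block $\Psi(b(y))_{10}$ commutes with $T$, and it vanishes unless $j=\tau i$.
\end{prop}

\begin{proof}
Suppose first that $\g=\g^{(i)}$. By Proposition~\ref{prop:S},
\[
\Psi(b(y))=DE\,(b(y)+y+\theta y)\,E^{-1}D^{-1}.
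\]
This has no terms of degree less than $-1$, and its $(1,0)$ block is $D_{11}\theta(y)D_{00}^{-1}$. The blocks $D_{00}$ and $D_{11}$ commute with $T$, because $[A,D]=0$ and $t_u$ is scalar on $V_0$ and on $V_1$. Also $\theta(y)\sv=0$ unless $j=\tau i$. This proves the proposition in this case.

Now let $\g$ be arbitrary. If $j\notin\{i,\tau i\}$, choose a dominant $h\in\fa$ with $\alpha_j(h)=0$ and $\alpha_i(h)>0$. The highest eigenspace of $h$ in $V$ is $V_0$. By Lemmas~\ref{lem:T}(2) and \ref{lem:wt}, we get $\Psi(b(y))_{n0}=0$ for all $n\geq1$.

If $j\in\{i,\tau i\}$, choose $h\in\fa$ with $\alpha_i(h)=0$ and $\alpha_k(h)=1$ for $k\in I_\circ\setminus\{i,\tau i\}$. The highest eigenspace of $h$ in $V$ is $V'$, and $\Psi(b(y))$ preserves it by Lemma~\ref{lem:wt}. None of $A$, $N$, $F$ and $\Delta_-(b(y))$ raises the eigenvalue of $h$ on $V$. Taking the diagonal block on $V'$ is therefore multiplicative on these elements. The block of $N$ is the sum of its terms indexed by roots of $\g^{(i)}$.

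Let $\mathscr A\subset\Y$ be generated by $\fk\cap\g^{(i)}$ and $T(\rho')$. By Lemma~\ref{lem:T}, it commutes with $T(h)$ and with $T(\rho-\rho')$. By (Y2), $t(\rho-\rho')$ is scalar on $V'$. So on $\mathscr A\otimes\End V'$ we have
\[
\ad A=\ad\big(T(\rho')+\pi_u(t(\rho'))\big).
\]
By \eqref{eq:F}, the blocks of $F$ and of $\Psi(b(y))$ on $V'$ have coefficients in $\mathscr A\otimes\End V'$.

The projection of Lemma~\ref{lem:lead} is an injective homomorphism on $\mathscr A$. It fixes $\fk\cap\g^{(i)}$ and, by \eqref{eq:T}, sends $T(\rho')$ to the element $T$ of $\rY(\g^{(i)})$. Hence it sends these two blocks to the matrices $F$ and $\Psi(b(y))$ constructed from $\g^{(i)}$ and $V'$. The proposition now follows from the first case.
\end{proof}

For each $i\in I_\circ$, define linear maps $W_i\otimes W_j\to\Y[[u^{-1}]]$ by
\begin{equation}\label{eq:Hdef}
\cH(u)(x\otimes y)=\frac1{d_i}\,\sv^*x\,\Psi(b(y))\,\sv,\qquad H(u)=\Big(1-\frac{d_i\delta_{ij}}{2u}\Big)^{-1}\cH(u).
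\end{equation}
Letting $i$ and $j$ vary, we obtain a map $H(u)$ on $W\otimes W$. By Proposition~\ref{prop:key}, its coefficients commute with $T$, and it vanishes on $W_i\otimes W_j$ for $j\ne\tau i$.

\section{Current relations}\label{sec:rel}

In this section we derive the relations among $b$ and $H(u)$.

\subsection{Notation}\label{ss:notation}
The space $W\otimes W$ is the direct sum of the spaces $W_i\otimes W_j$ $(i\ne j)$, $S^2W_i$ and $\Lambda^2W_i$. Define $\Theta(s),\wt\Theta(s)\in\End(W\otimes W)[s]$ by the following table, which also records $M$ and $G$.
\begin{equation}\label{eq:Theta}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
&W_i\otimes W_j\ (i\neq j)&S^2W_i&\Lambda^2W_i\\ \hline
\Theta(s)&s-\frac12\Omega&s-\frac12\Omega&(s-d_i)(s+d_i-\frac12\Omega)\\
\wt\Theta(s)&s+\frac12\Omega&s+\frac12\Omega&(s+d_i)(s-d_i+\frac12\Omega)\\
M&\frac12\Omega&\frac12\Omega&\frac12\Omega-d_i\\
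G&-2M&2d_i-2M&-2d_i-2M
\end{array}
\end{equation}
On a given summand, $k\in\{1,2\}$ denotes the degree of $\Theta$, so that $\wt\Theta(s)=(-1)^k\Theta(-s)$. Put
\[
R(s)=\wt\Theta(s)\Theta(s)^{-1}=1+\Omega s^{-1}+\cdots,\qquad\bR_a(u,z)=R_{1a}(u-z)\,R_{2a}(-u-z).
\]
Rational functions of $u$ and $z$ are expanded in powers of $u^{-1}$, with coefficients polynomial in $z$. In particular, $\bR_a$ is always expanded in its first argument.

We regard $b$ and $H(u)$ as algebra-valued linear maps, extended to series coefficientwise. Subscripts name tensor factors, and the order of the symbols is the order of multiplication. Operators written to the right are applied to the argument. For example, for $x,y\in W$ and $\xi\in W\otimes W$,
\[
b_2b_1(z_1^rz_2^s\,x\otimes y)=b^{(s)}(y)\,b^{(r)}(x),\qquad H_{12}(u)b_3(\xi\otimes yz^s)=H(u)(\xi)\,b^{(s)}(y).
\]
We write $\Res_u$ for the coefficient of $u^{-1}$. Finally, set
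\[
\eta_r(x\otimes y)=[x,\theta y]+(-1)^r[\theta x,y]\in\fl.
\]
Then $\eta_0$ takes values in $\fm$, and
\begin{equation}\label{eq:eta0}
[b(x),b(y)]=b([x,y])+\eta_0(x\otimes y).
\end{equation}

\subsection{The top corner of the coaction}
Fix $i$ as in Section~\ref{sec:GD}, and put $g_j(z)=1+d\delta_{ij}/(z-u)$.

\begin{lem}\label{lem:blocks}
Let $\phi\in W_j[z]$, $x\in W_i$ and $X=\Psi(b(\phi))$. Then $X_{0n}=0$ and $X_{n0}=0$ for $n\geq2$, and
\begin{align*}
X_{00}&=b(g_j\phi),&\sv^*X_{01}&=\sv^*\phi(u),\\
\sv^*xX_{10}\sv&=d\,\cH(u)(x\otimes\phi(-u)),&\sv^*xX_{11}&=\sum b(g_j\phi')\,\sv^*x',
\end{align*}
where $R(u-z)(x\otimes\phi)=\sum x'\otimes\phi'$.
\end{lem}

\begin{proof}
We have $\Psi(b(z\phi))=[A,\Psi(b(\phi))]$. On the four displayed blocks, $\ad A$ acts as $\ad T$, $\ad T+u$, $\ad T-u$ and $\ad T$. In view of Proposition~\ref{prop:key}, we may therefore assume that $\phi=y\in W_j$. The assertions on $X_{n0}$ for $n\ge1$ then hold by that proposition and \eqref{eq:Hdef}.

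Let $F_{-1}$ be the part of $F$ of degree $-1$. Then $X$ has no terms of degree greater than $1$, and its parts of degrees $1$ and $0$ are $y$ and $b(y)+[y,F_{-1}]$. By \eqref{eq:F}, $[A,F_{-1}]=\sum_{n_\alpha=1}b(e_\alpha)\otimes f_\alpha$. Solving this equation with \eqref{eq:norm} and Lemma~\ref{lem:top}, we find
\begin{equation}\label{eq:F10}
\sv^*xF_{-1}\sv=d\,b\Big(\frac x{z-u}\Big),\qquad\sv^*xyF_{-1}=\sum b(\phi'')\,\sv^*x'',
\end{equation}
where $\sum x''\otimes\phi''=G(z-u+M)^{-1}(x\otimes y)$. This gives $X_{00}$. It also gives $X_{11}$, provided that
\[
1+\frac G{s+M}-\frac{d\delta_{ij}P}s=\frac{s+d\delta_{ij}}s\,R(-s),\qquad s=z-u.
\]
In the three columns of \eqref{eq:Theta}, both sides are equal, respectively, to
\[
\frac{s-M}{s+M},\qquad\frac{(s+d)(s-M)}{s(s+M)},\qquad\frac{(s-d)(s-M)}{s(s+M)}.\qedhere
\]
\end{proof}

\subsection{Relations between root currents}
For $\phi\in(W\otimes W)[z_1,z_2]$, put
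\[
\Gamma(\phi)=b_1b_2\,\Theta(z_1-z_2)\phi-b_2b_1\,\wt\Theta(z_1-z_2)\phi.
\]
The definitions give
\begin{equation}\label{eq:Gamma}
[T,\Gamma(\phi)]=\Gamma\big((z_1+z_2)\phi\big),\qquad\Gamma\big(P\phi(z_2,z_1)\big)=(-1)^{k+1}\Gamma(\phi).
\end{equation}

\begin{prop}\label{prop:bb}
For $\xi$ in any of the summands in \eqref{eq:Theta}, we have
\begin{equation}\label{eq:HG}
H(u)\Theta(2u)\xi=2u\la\xi\ra+2(2u)^{k-1}\eta_0(\xi)+\Gamma\Big(\frac\xi{u-z_1}\Big).
\end{equation}
Every $\Gamma(\phi)$ commutes with $T$, and
\begin{equation}\label{eq:bbsym}
\Gamma(\phi)=\Res_uH(u)\Theta(2u)\phi(u,-u),\qquad H(u)=H(-u)PR(2u).
\end{equation}
\end{prop}

\begin{proof}
Let $\xi=x\otimes y\in W_i\otimes W_j$. Put $p=u-z_1$, $q=u-z_2$ and $\Phi(\xi)=d^{-1}\sv^*(\xi)F\sv$. Apply $\sv^*x$ and $\sv$ to the identity $(b(y)+y+\theta y)F=F\,\Psi(b(y))$. By \eqref{eq:F10} and Lemma~\ref{lem:blocks}, the result is
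\begin{equation}\label{eq:HPhi}
\cH(u)\xi=\la\xi\ra+\Phi(\xi)+b_1b_2\,\frac{q-d\delta_{ij}}{pq}\,\xi-b_2b_1\,\frac\xi p.
\end{equation}
Next apply $\sv^*(\xi)$ and $\sv$ to \eqref{eq:F}. Use Lemma~\ref{lem:top}, and the equality $\sv^*xyf_\alpha\sv=d\,([x,y],f_\alpha)$ for $n_\alpha=2$. Writing $[\xi]=[x,y]$, we get
\[
\Phi\big((2u-M)\xi\big)-[T,\Phi(\xi)]=b_2b_1\,\frac{G\xi}p-2b([\xi])-\tfrac12\la G\xi\ra.
\]
Since $\cH(u)$ commutes with $T$, this eliminates $\Phi$ from \eqref{eq:HPhi}:
\begin{equation}\label{eq:master}
\begin{split}
\cH(u)(2u-M)\xi={}&\big\la(2u-M-\tfrac12G)\xi\big\ra-2b([\xi])\\
&+b_1b_2\,\frac{(p+q-M)(q-d\delta_{ij})}{pq}\,\xi-b_2b_1\,\frac{p+q-M-G}p\,\xi.
\end{split}
\end{equation}
By linearity, this holds for all $\xi\in W_i\otimes W_j$.

Let $s=z_1-z_2=q-p$. If $j=i$ and $P\xi=\pm\xi$, then $b_2b_1\,\chi(p,q)\xi=\pm b_1b_2\,\chi(q,p)\xi$. In these two cases we combine the last two terms of \eqref{eq:master} using the identities
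\begin{align*}
(p+q-M)(q-d)-p(p+q+M-2d)&=(p+q-d)(s-M),\\
(p+q-M)(q-d)+p(p+q+M+2d)&=4pq+(s-d)(s-M).
\end{align*}
If $j\ne i$, we use $p+q=2p+s$. With \eqref{eq:Theta} and \eqref{eq:eta0}, we obtain
\begin{equation}\label{eq:cases}
\cH(u)(2u-M)\xi=
\begin{cases}
2u\la\xi\ra+2\eta_0(\xi)+\Gamma\big(\frac1p\xi\big)&\text{if }j\ne i,\\[2pt]
(2u-d)\la\xi\ra+\frac12\Gamma\big(\frac{p+q-d}{pq}\xi\big)&\text{if }\xi\in S^2W_i,\\[2pt]
2\eta_0(\xi)+\frac12\Gamma\big(\frac1{pq}\xi\big)&\text{if }\xi\in\Lambda^2W_i.
\end{cases}
\end{equation}

Fix $\xi$ in one of these cases. Let $\mathcal P$ be the set of $\chi\in\bC[z_1,z_2]$ such that $\Gamma(\chi\xi)$ commutes with $T$. By \eqref{eq:Gamma}, it is a module over $\bC[z_1+z_2]$. In the first case, \eqref{eq:cases} shows that $\mathcal P$ contains every $z_1^r$, so it contains all polynomials.

In the other two cases, $\mathcal P$ contains the antisymmetric polynomials, by \eqref{eq:Gamma}. It also contains the coefficients of $1/pq$, because $p+q-d$ is an invertible series over $\bC[z_1+z_2]$. These coefficients are the complete symmetric polynomials, and those of even degree are not divisible by $z_1+z_2$. By induction on the degree, they generate all symmetric polynomials over $\bC[z_1+z_2]$. Again $\mathcal P$ contains all polynomials.

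Thus $\Gamma(\phi)$ commutes with $T$, and depends only on $\phi(z,-z)$. We may therefore replace $p+q$ by $2u$ inside $\Gamma$. In the last two cases we also have $\Gamma(\xi/p)=\Gamma(\xi/q)$, and hence $u\,\Gamma(\xi/pq)=\Gamma(\xi/p)$. Note that $\eta_0$ vanishes on $S^2W_i$ and $\la\cdot\ra$ vanishes on $\Lambda^2W_i$. Now \eqref{eq:Hdef} and \eqref{eq:cases} give \eqref{eq:HG}.

The first relation in \eqref{eq:bbsym} follows for $\phi=z_1^r\xi$, and hence for all $\phi$. By \eqref{eq:Gamma}, the substitution $(u,\xi)\mapsto(-u,P\xi)$ multiplies the right side of \eqref{eq:HG} by $(-1)^k$. This is the second relation.
\end{proof}

By \eqref{eq:HG}, we can write
\begin{equation}\label{eq:Hmodes}
H(u)\xi=\la\xi\ra+\sum_{r\ge0}H^{(r)}(\xi)\,u^{-r-1},
\end{equation}
where $H^{(0)}(\xi)=\eta_0(\xi)+\frac14\la\Omega\xi\ra$ and $H^{(r)}(\xi)$ has filtration degree at most $r$.

\subsection{Relations involving $H(u)$}

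\begin{prop}\label{prop:Hb}
On $W\otimes W\otimes W[z]$ we have $H_{12}(u)\,b_3=b_3\,H_{12}(u)\,\bR_3(u,z)$.
\end{prop}

\begin{proof}
Let $x\in W_i$ and $\phi\in(W\otimes W_j)[z_2,z_3]$, where $\phi$ occupies the factors $2$ and $3$. By Proposition~\ref{prop:bb} and Lemma~\ref{lem:wt},
\[
\sv^*x\,\Psi\big(\Gamma((u+z_3)\phi)\big)\,\sv=0.
\]
Expand the left side by Lemma~\ref{lem:blocks}. The block $\Psi(b_3)_{10}$ evaluates $z_3$ at $-u$, so the terms containing it vanish. Only $\Psi(b_2)_{10}\Psi(b_3)_{00}$ and $\Psi(b_3)_{11}\Psi(b_2)_{10}$ remain. They give
\[
\cH_{12}(u)b_3(x\otimes\phi')=b_3\cH_{12}(u)\,R_{13}(u-z)R_{23}(-u-z)(x\otimes\phi'),
\]
where $\phi'=g_j(z)(u+z)\Theta(-u-z)\,\phi(-u,z)$. The factor in front of $\phi$ is an invertible Laurent series in $u^{-1}$, so the identity holds for every $\phi'$. Finally, $H(u)$ and $\cH(u)$ differ by a scalar series on each $W_i\otimes W_{i'}$, and $\bR_3$ preserves these summands.
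\end{proof}

\begin{prop}\label{prop:HH}
On $W^{\otimes4}$ we have
\[
H_{12}(v)H_{34}(u)=H_{34}(u)H_{12}(v)\,\bR_4(v,-u)\,\bR_3(v,u).
\]
\end{prop}

\begin{proof}
Restrict the third factor to $W_i$, and the first two to $W_j\otimes W_{j'}$. Apply $\Psi$ to Proposition~\ref{prop:Hb}, written in the variable $v$. By Lemma~\ref{lem:wt}, $\Psi(H(v))$ is block diagonal. Let $H'(v)$ be its $(0,0)$ block. By Lemma~\ref{lem:blocks}, the $(0,1)$ block of the relation says that
\[
\sv^*x\,\Psi(H(v)\xi)_{11}=\sum H'(v)(\xi')\,\sv^*x',\qquad\text{where }\sum\xi'\otimes x'=\bR_3(v,u)^{-1}(\xi\otimes x).
\]
Substituting this into the $(1,0)$ block gives
\[
H'_{12}(v)\,\cH_{34}(u)\,\bR_3(v,u)^{-1}=\cH_{34}(u)\,H'_{12}(v)\,\bR_4(v,-u).
\]
It therefore suffices to show that $H'(v)=\gamma(v)H(v)$, where $\gamma(v)$ is the expansion in $v^{-1}$ of the scalar function
\begin{equation}\label{eq:gamma}
g_j(v)g_{j'}(-v)=1+\lambda\Big(\frac{\delta_{ij}}{v-u}-\frac{\delta_{ij'}}{v+u}\Big),\qquad\lambda=d\Big(1-\frac{d\delta_{ij}\delta_{ij'}}{2u}\Big).
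\end{equation}
We compare the two sides after composing with $\Theta(2v)$.

For $\phi\in(W_j\otimes W_{j'})[z_1,z_2]$, put $\sigma(v)=H(v)\Theta(2v)\phi(v,-v)$. Lemma~\ref{lem:blocks} and the second relation in \eqref{eq:bbsym} give
\[
\Psi(\Gamma(\phi))_{00}=\Gamma\big(g_j(z_1)g_{j'}(z_2)\phi\big)+\lambda\big(\delta_{ij}\sigma(u)-\delta_{ij'}\sigma(-u)\big).
\]
By \eqref{eq:bbsym}, the first term is the residue of $\sigma(v)$ times \eqref{eq:gamma}, expanded in $u^{-1}$. The second term is exactly the change in this residue when \eqref{eq:gamma} is expanded in $v^{-1}$ instead. Hence
\[
\Res_vH'(v)\Theta(2v)\phi(v,-v)=\Res_v\gamma(v)\sigma(v)
\]
for all $\phi$, so the coefficients of negative powers of $v$ agree.

For the remaining coefficients use \eqref{eq:HG}. With $\epsilon=d(\delta_{ij}-\delta_{ij'})$, we have
\[
\Psi(\eta_0(\xi))_{00}=\eta_0(\xi)+\varpi_i(\eta_0(\xi))=\eta_0(\xi)+\epsilon\la\xi\ra,\qquad\gamma(v)=1+\epsilon v^{-1}+\cdots,
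\]
and $\epsilon=0$ when $k=2$. So $H'(v)\Theta(2v)\xi$ and $\gamma(v)H(v)\Theta(2v)\xi$ both have the polynomial part $2(v+\epsilon)\la\xi\ra+2(2v)^{k-1}\eta_0(\xi)$.
\end{proof}

\section{Drinfeld type presentations}\label{sec:Dr}

In this section we show that the relations found above are defining relations. We assume that $\fk$ contains no nonzero ideal of $\g$. For simple $\g$, this means $\theta\ne\mathrm{id}$. The assumption implies $[\g_1,\g_{-1}]=\fl$. Hence the image of $\eta_r$ is $\fm$ for even $r$ and $\fa$ for odd $r$.

\subsection{Main results}

\begin{thm}[Drinfeld presentation of the twisted Yangian]\label{thm:main}
The twisted Yangian $\Y$ is generated by the vector space $\fk$ and by elements $b^{(r)}(x)$, $H^{(r)}(\xi)$, for $r\in\bN$, linear in $x\in W$ and $\xi\in W\otimes W$, subject only to the following relations. In degree zero, $\fk$ satisfies its Lie algebra relations, and
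\begin{equation}\label{R0}
b^{(0)}(x)=x+\theta x,\qquad H^{(0)}(\xi)=\eta_0(\xi)+\tfrac14\la\Omega\xi\ra.
\end{equation}
In the notation of \S\ref{ss:notation} and \eqref{eq:Hmodes}, the current relations are
\begin{gather}
H(u)=H(-u)PR(2u),\qquad H(u)|_{W_i\otimes W_j}=0\quad(j\ne\tau i),\label{Rsym}\\
H_{12}(u)H_{34}(v)=H_{34}(v)H_{12}(u)\,\bR_4(u,-v)\,\bR_3(u,v),\label{RHH}\\
H_{12}(u)\,b_3=b_3\,H_{12}(u)\,\bR_3(u,z),\label{RHb}\\
b_1b_2\,\Theta(z_1-z_2)\phi-b_2b_1\,\wt\Theta(z_1-z_2)\phi=\Res_uH(u)\Theta(2u)\phi(u,-u),\label{Rbb}
\end{gather}
for all $\phi\in(W\otimes W)[z_1,z_2]$. The generators are realized in $\rY$ by \eqref{eq:bdef} and \eqref{eq:HG}.
\end{thm}

The proof is given in \S\ref{ss:proof}. It also recovers the PBW theorem $\gr\Y=\rU(\g[z]^\theta)$ of \cite{BR17,Lu26}, and shows that $H^{(r)}(\xi)$ has symbol $\eta_r(\xi)z^r$ for $r\geq1$. The next statement identifies the subalgebra that replaces the commutative algebra of Cartan currents.

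\begin{cor}\label{cor:levi}
The elements $H^{(r)}(\xi)$ generate the centralizer of $T$ in $\Y$. Its associated graded algebra is $\rU(\fl[z]^\theta)$.
\end{cor}

\begin{proof}
These elements commute with $T$, and their symbols generate $\rU(\fl[z]^\theta)$. Conversely, by the proof of Lemma~\ref{lem:lead}, the symbol of an element of the centralizer lies in $\rU(\fl[z])\cap\rU(\g[z]^\theta)=\rU(\fl[z]^\theta)$.
\end{proof}

\subsection{Examples}
\emph{Split types.} Take $\theta e_{\alpha_i}=-f_{\alpha_i}$. Each $W_i$ is a line, and $\Omega$ acts on $W_i\otimes W_j$ by $a_{ij}=(\alpha_i,\alpha_j)$. Put $b_{i,r}=b^{(r)}(e_{\alpha_i})$ and
\[
\sum_{r\ge-1}h_{i,r}u^{-r-1}=-\Big(1-\frac{d_i}{2u}\Big)H(u)(e_{\alpha_i}\otimes e_{\alpha_i}).
\]
Then $h_{i,-1}=1$. Relations \eqref{Rsym} and \eqref{RHH} say that $h_{i,2r}=0$ and $[h_{i,r},h_{j,s}]=0$. Relations \eqref{RHb} and \eqref{Rbb} become
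\begin{align*}
[h_{i,r+1},b_{j,s}]-[h_{i,r-1},b_{j,s+2}]&=a_{ij}\{h_{i,r-1},b_{j,s+1}\}+\tfrac14a_{ij}^2[h_{i,r-1},b_{j,s}],\\
[b_{i,r+1},b_{j,s}]-[b_{i,r},b_{j,s+1}]&=\tfrac12a_{ij}\{b_{i,r},b_{j,s}\}-2\delta_{ij}(-1)^rh_{i,r+s+1}.
\end{align*}
These are the relations of \cite{LWZa,LWZb}, and the relations of $\fk$ amount to the finite type Serre relations.

In the next examples, long roots have squared length $2$.

\emph{Type AIII.} Let $\g=\mathfrak{sl}_{p+q}$ and $\fk=\mathfrak s(\mathfrak{gl}_p\oplus\mathfrak{gl}_q)$, with $n=q-p\ge2$. All $W_i$ are lines, except for $W_p\cong\bC^n$ and its dual $W_q$. We have
\[
R(s)=\frac{s+P}{s-1}\ \text{ on }W_p^{\otimes2}\text{ and }W_q^{\otimes2},\qquad R(s)=1-\frac{2n\,\Pi}{2s+n}\ \text{ on }W_p\otimes W_q,
\]
where $\Pi$ is the projection onto the invariants.

\emph{The pair $(\mathfrak{so}_{n+2},\mathfrak{so}_{n+1})$, $n\geq3$.} Here $W=\bC^n$ and $d_i=1$. The operator $\Omega$ acts by $2$, $0$ and $2-n$ on traceless symmetric, antisymmetric and invariant tensors, respectively.

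\emph{Type FII.} Here $W$ is the spin module of $\fm=\mathfrak{so}_7$, and $d_i=\frac12$. On the summands of $W\otimes W$ of dimensions $35,21,7,1$, the operator $\Omega$ acts by $1,0,-2,-5$. The corresponding eigenvalues of $R(s)$ are
\[
\frac{2s+1}{2s-1},\qquad1,\qquad\frac{(2s+1)(2s-3)}{(2s-1)(2s+3)},\qquad\frac{2s-5}{2s+5}.
\]

\subsection{Invariant forms on the nilradical}
Invariant forms on a Lie algebra contribute to the second cohomology of its current algebras \cite{NW08}. The next lemma excludes such contributions in the degrees that we need. For the nilradical of a Borel subalgebra, compare \cite{Mag11}.

\begin{lem}\label{lem:form}
Let $\kappa$ be a bilinear map from $\fn\times\fn$ to a vector space such that $\kappa([x,y],w)=\kappa(x,[y,w])$ for all $x,y,w\in\fn$. Then $\kappa([x,y],w)=0$ for all $x,y,w\in\fn$.
\end{lem}

\begin{proof}
The expression $\kappa([x,y],w)$ is alternating. Call a triple $\{\alpha,\beta,\gamma\}$ of roots of $\fn$ \emph{bad} if $\kappa([e_\alpha,e_\beta],e_\gamma)\ne0$. A bad triple has the following properties, where all the roots named are roots of $\fn$.
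\begin{enumerate}
\item[(i)] Its pairwise sums are roots. In particular, it lies in one simple ideal.
\item[(ii)] If $\alpha+\beta=\alpha'+\beta'$, then $\{\alpha',\beta',\gamma\}$ is bad.
\item[(iii)] If $\gamma=\gamma'+\gamma''$, then $\{\alpha+\beta,\gamma',\gamma''\}$ is bad.
\end{enumerate}
Suppose that a bad triple exists. In simply laced types we regard all roots as long. If $\alpha$ is long, then (i) gives $2(\alpha,\beta)\le-|\alpha|^2$ and $2(\alpha,\gamma)\le-|\alpha|^2$. Hence
\[
|\alpha+\beta+\gamma|^2\le|\beta+\gamma|^2-|\alpha|^2\le0,
\]
which is impossible for positive roots. So every bad triple consists of short roots. By (iii), no two of its members differ by a long root of $\fn$. This excludes type $G_2$, where two of the three positive short roots differ by the long simple root and there are no black nodes.

If all three pairwise sums were short, then again $|\alpha+\beta+\gamma|^2=0$. So we may assume that $\alpha+\beta$ is long. Then $\alpha\perp\beta$, and $\alpha-\beta$ is a long root, which must be a root of $\fl$. Thus $\alpha+\beta$ restricts to $2\alpha$ on $\fa$, and the restricted root system is not reduced. Outside the simply laced types, this happens only in types CII and FII.

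In type CII, we have $\fl=\mathfrak{gl}_2^{\oplus p}\oplus\mathfrak{sp}_{2n-4p}$ inside $\mathfrak{sp}_{2n}$. We may write $\alpha=\epsilon_a+\epsilon_m$ and $\beta=\epsilon_a-\epsilon_m$ with $a\le2p<m$. By (i), $\gamma=\epsilon_c-\epsilon_a$, where $c$ lies in an earlier $\mathfrak{gl}_2$ block than $a$. Let $a'$ be the other index in the block of $a$. By (ii), the triple $\{\epsilon_c-\epsilon_{a'},\epsilon_{a'}+\epsilon_m,\beta\}$ is bad. This contradicts (i), since $\epsilon_c-\epsilon_{a'}+\beta$ is not a root.

In type FII, we have $\fn=\g_1\oplus\g_2$. By (i), all three roots belong to $\g_1$, whose roots are $\frac12(1,\pm1,\pm1,\pm1)$. We may assume that $\alpha+\beta=(1,1,0,0)$. In (ii), take $\alpha'=\frac12(1,1,*,*)$ with the same last two coordinates as $\gamma$. Then $\alpha'+\gamma$ is not a root, which contradicts (i).
\end{proof}

\subsection{Proof of the presentation}\label{ss:proof}

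\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\YD$ be the algebra with the stated generators and relations. Filter it by $\deg\fk=0$ and $\deg b^{(r)}=\deg H^{(r)}=r$. Propositions~\ref{prop:key} and \ref{prop:bb}--\ref{prop:HH} give a filtered homomorphism $\YD\to\Y\subset\rY$. We must show that it is bijective.

\emph{Step 1. The graded relations.} Write $\bar b^{(r)}$ and $\bar H^{(r)}$ for the symbols in $\gr\YD$, with the convention $\bar H^{(0)}=\eta_0$. Relation \eqref{Rsym} gives
\begin{equation}\label{eq:g1}
\bar H^{(r)}(P\xi)=(-1)^{r+1}\bar H^{(r)}(\xi).
\end{equation}
The coefficient of $u^{-r-1}$ in $\bR_3(u,z)$ is $(\Omega_{13}-(-1)^r\Omega_{23})z^r$ plus lower powers of $z$. Applying $\Omega_{13}-(-1)^r\Omega_{23}$ to $\xi\otimes y$, and then $\la\cdot\ra$ to the first two factors, gives $[\eta_r(\xi),y]$. Hence \eqref{RHb}, and the coefficient of $v^{-1}$ in \eqref{RHH}, yield
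\begin{align}
[\bar H^{(r)}(\xi),\bar b^{(s)}(y)]&=\bar b^{(r+s)}([\eta,y]),\label{eq:g2}\\
[\bar H^{(r)}(\xi),\eta_0(x\otimes y)]&=\bar H^{(r)}\big([\eta,x]\otimes y+(-1)^rx\otimes[\eta,y]\big),\label{eq:g3}
\end{align}
where $\eta=\eta_r(\xi)$. For $\chi\in\bC[z_1,z_2]$ homogeneous of degree $r$, we also have
\begin{equation}\label{eq:g4}
(\bar b_1\bar b_2-\bar b_2\bar b_1)\big((z_1-z_2)\chi\,\xi\big)=2\chi(1,-1)\,\bar H^{(r+1)}(\xi).
\end{equation}
When $k=1$, this is the top degree part of \eqref{Rbb}. The same is true for $\xi\in\Lambda^2W_i$ and antisymmetric $\chi$, since then $\chi$ is divisible by $z_1-z_2$. For $\xi\in\Lambda^2W_i$ and symmetric $\chi$, the left side vanishes identically. The right side vanishes too, by \eqref{eq:g1} if $r$ is even, and because $\chi(1,-1)=0$ if $r$ is odd.

Let $\fL\subset\gr\YD$ be the graded Lie subalgebra generated by $\fk$ and all $\bar b^{(r)}(x)$. By \eqref{eq:g4}, it contains all $\bar H^{(r)}(\xi)$, so it generates the algebra $\gr\YD$. The map $\gr\YD\to\gr\rY$ restricts to a homomorphism $\varphi\colon\fL\to\g[z]^\theta$ with
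\[
\varphi(\bar b^{(r)}(x))=xz^r+\theta(x)(-z)^r,\qquad\varphi(\bar H^{(r)}(\xi))=\eta_r(\xi)z^r.
\]
The second formula follows from the first and \eqref{eq:g4}. The degree zero part of $\fL$ is the image of $\fk$, so $\varphi$ is bijective in degree zero. We show that it is bijective in all degrees.

\emph{Step 2. The nilpotent part.} Let $\fL^0$ be the span of all $\bar H^{(r)}(\xi)$. It is a subalgebra, by \eqref{eq:g2} and \eqref{eq:g4}. Let $\fL^n$ be spanned by $\fL^0$ and the Lie monomials of length at most $n$ in the $\bar b^{(r)}(x)$. This is a Lie algebra filtration by \eqref{eq:g2}. It is exhaustive, because $\fm$ and $b(W)$ generate $\fk$. Since $W$ generates $\fn$, we have
\[
\varphi(\fL^n)=\g[z]^\theta\cap\bigoplus_{|m|\le n}\g_m[z].
\]
Thus $\varphi$ is surjective, and it induces a surjective homomorphism
\begin{equation}\label{eq:N}
\fN=\bigoplus_{n\ge1}\fN_n\longrightarrow\fn[z],\qquad\fN_n=\fL^n/\fL^{n-1},
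\end{equation}
which is bijective in $z$-degree zero. We prove by induction on $n$ that $\fN_n\to\g_n[z]$ is bijective. The case $n=1$ is clear.

Let $n\ge2$, and identify $\fN_m$ with $\g_m[z]$ for $m<n$. Fix $r,s\in\bN$. For $x\in\g_m$ and $w\in\g_{n-m}$ with $0<m<n$, put
\[
\kappa(x,w)=[xz^{r+1},wz^s]-[xz^r,wz^{s+1}]\in\fN_n.
\]
Let $\kappa$ vanish on homogeneous pairs in $\fn\times\fn$ of any other total degree. If $n=2$, then $\kappa=0$ by \eqref{eq:g4}. If $n\ge3$, take homogeneous $x,y,w\in\fn$ of total degree $n$. By induction, $[xz^{r+1},wz^s]=[xz^r,wz^{s+1}]$ in $\fN$. Applying $\ad y$ gives $\kappa([x,y],w)=\kappa(x,[y,w])$. In a pair of total degree $n\geq3$, one member lies in $[\fn,\fn]$. Hence $\kappa=0$ by Lemma~\ref{lem:form}.

So $[xz^r,wz^s]\in\fN_n$ depends on $r,s$ only through $r+s$. Choose an element of $\fL^0$ of degree one which $\varphi$ sends to $\rho z$. It induces a derivation $\partial$ of $\fN$, which acts on $\fN_m$ as multiplication by $mz$ for $m<n$. Therefore
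\[
[xz^r,wz^s]=n^{-r-s}\,\partial^{r+s}[x,w].
\]
Each $z$-homogeneous component of $\fN_n$ is thus an image of the component of $z$-degree zero, which is $\g_n$. This completes the induction, and \eqref{eq:N} is bijective. Consequently $\ker\varphi\subset\fL^0$.

\emph{Step 3. The Levi part.} Let $r\geq1$, and suppose that $\bar H^{(r)}(\xi)\in\ker\varphi$, that is, $\eta_r(\xi)=0$. By \eqref{eq:g3}, this element commutes with $\fm$. The map $\bar H^{(r)}$ is $\fm$-equivariant, by \eqref{eq:g2} and \eqref{eq:g4}. By complete reducibility and \eqref{Rsym}, we may therefore assume that $\xi$ is an $\fm$-invariant element of $\bigoplus_iW_i\otimes W_{\tau i}$. By Schur's lemma,
\[
\xi=\sum_{i\in I_\circ}a_i\omega_i,\qquad\omega_i=\sum_{e_\alpha\in W_i}e_\alpha\otimes\theta f_\alpha.
\]
We have $P\omega_i=\omega_{\tau i}$ and $\eta_r(\omega_i)=c_i-(-1)^rc_{\tau i}$, where $c_i=\sum_{e_\alpha\in W_i}[e_\alpha,f_\alpha]$. Under $\fh\cong\fh^*$, the element $c_i$ is congruent to $(\dim W_i)\alpha_i$ modulo the black simple roots. So the $c_i$ are linearly independent, and $\eta_r(\xi)=0$ forces $a_{\tau i}=(-1)^ra_i$. Then $P\xi=(-1)^r\xi$, and \eqref{eq:g1} gives $\bar H^{(r)}(\xi)=0$. Hence $\varphi$ is an isomorphism.

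\emph{Step 4. Conclusion.} We now have homomorphisms
\[
\rU(\g[z]^\theta)\cong\rU(\fL)\longrightarrow\gr\YD\longrightarrow\gr\rY=\rU(\g[z]).
\]
The first arrow is surjective, and the composite is the natural inclusion. So the second arrow is injective, and hence so is $\YD\to\Y$.

The image of $\YD$ contains $\fk$ and the elements $b^{(1)}(x)=[T,b(x)]\in B(x-\theta x)+\rU(\fk)$ for $x\in W$. Since $\varphi$ is surjective in degree one, the vectors $x-\theta x$ generate $\fp$ as a $\fk$-module. The image therefore contains $B(\fp)$, and equals $\Y$.
\end{proof}

\end{document}
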